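\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cZ}{{\mathcal Z}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Chern classes of de Rham cohomology]
{The Chern classes of de Rham cohomology and the $\ell$-adic Abel-Jacobi map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
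For a vector bundle with a regular integrable connection on a smooth quasi-projective variety over a finitely generated field of characteristic $0$, we prove that the $\ell$-adic Abel-Jacobi classes of the Chern classes $c_i$ vanish rationally for $i\ge2$. The same holds for the canonical extension to a compactification if the local monodromy is unipotent. This proves the Abel-Jacobi part of a conjecture of Esnault for the de Rham cohomology of every proper smooth family, in each degree separately.
\end{abstract}

\maketitle

A proper smooth family over a base $U$ gives two kinds of characteristic classes in the \'etale cohomology of $U$. One kind comes from the de Rham cohomology bundles and the other from the \'etale local systems. Saito \cite{Sa} formulated a relation between them in degree $2$, for Stiefel-Whitney classes. He proved it for hypersurfaces by combining a crystalline computation, a transcendental argument and the Chebotarev density theorem.

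We study the corresponding question for Chern classes of all degrees. The Chern classes of a finite local system are torsion, so one expects the same of the de Rham bundles. A conjecture of Esnault predicts this already in the Chow group, for each bundle ${\mathcal H}^q_{dR}$ and for its canonical extension to a compactification (see \cite{EV2,IS1}). It is known in weight one \cite{vdG,EV2}, for families of surfaces, and for the alternating sum over $q$ \cite{IS1}. These results rest on the Riemann-Roch theorem, which does not separate the degrees in general.

The classes in question are homologically trivial, and the first invariant which can detect them is the Abel-Jacobi class. For the complex Abel-Jacobi map, Reznikov \cite{R} proved Bloch's conjecture \cite{B} that it is torsion for every flat bundle on a projective variety and $i\ge2$. Iyer and Simpson \cite{IS2} treated canonical extensions across a smooth divisor. Vanishing of a complex Abel-Jacobi class is not known to imply vanishing of the $\ell$-adic one. On the $\ell$-adic side, Esnault and Harris \cite{EH} treated flat automorphic bundles on compact Shimura varieties, using Hecke operators.

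Families of varieties usually degenerate, so our main concern is a base which is not proper. We prove that the $\ell$-adic Abel-Jacobi class of $c_i$ vanishes, for every $\ell$, in the following cases: 1. The canonical extension of a connection with unipotent monodromy along an arbitrary divisor with simple normal crossings, for $i\ge2$. 2. Any regular connection on a smooth quasi-projective variety, for $i\ge2$. 3. The bundle ${\mathcal H}^q_{dR}$ of any proper smooth family over such a variety, for every $q$ and $i\ge1$. They are deduced in Corollary \ref{cormain} from Theorem \ref{thmain}. We do not obtain the vanishing in the Chow group, nor that of the higher Abel-Jacobi invariants.

The central step is Theorem \ref{thcomp}. Over a $p$-adic field, it identifies the integral $\ell$-adic Chern classes of a periodic logarithmic connection with those of a local system modulo $p$. It is a comparison of the kind proposed in \cite{Sa}, valid in every degree. The Higgs-de Rham flow of Lan, Sheng and Zuo \cite{LSZ2} and Langer \cite{La1,La2} makes it applicable at almost every prime. Flows were used in a similar way for rigid connections in \cite{EG}.

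We recall the Chern classes of modular representations in Section \ref{scls} and state the theorem in Section \ref{sthm}. In Section \ref{strs}, we bound the order of the secondary classes of local systems modulo $p$, independently of $p$. After a lemma on specialization in Section \ref{ssp}, we prove the comparison in Section \ref{scris}. In Section \ref{sart}, we put these together using the Chebotarev density theorem.

\section{Chern classes of modular representations}\label{scls}

We fix a prime number $\ell$. Cohomology with coefficients in $\Z_\ell(i)$ or $\Q_\ell(i)$ means continuous \'etale cohomology \cite{J}.

Let $k$ be a finite field of characteristic $p\neq\ell$ and $G$ be a finite group. A representation $V$ of $G$ over $k$ is a vector bundle on the classifying stack $BG_k$. It has Chern classes $c_i(V)\in H^{2i}(BG_k,\Z_\ell(i))$, introduced by Grothendieck \cite{G}. For $i\ge1$, we have $H^*(BG_k,\Q_\ell(i))=H^*(k,\Q_\ell(i))=0$. Hence there is a unique class
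\begin{equation}
\hat c_i(V)\in H^{2i-1}(BG_k,\Q_\ell/\Z_\ell(i))
\label{eqchat}
\end{equation}
whose image by the boundary map is $c_i(V)$.

Let $A_p$ denote the group $\Q_\ell/\Z_\ell(i)(\bar\F_p)$. We regard it as an abstract abelian group, isomorphic to $\Q_\ell/\Z_\ell$. Restricting (\ref{eqchat}) to $\bar\F_p$, we obtain a class in $H^{2i-1}(G,A_p)$. If $\Gamma$ is a finitely generated group, every representation $\rho\colon\Gamma\to GL_r(\bar\F_p)$ has finite image. By pull-back, we obtain the secondary class
$$cs_i(\rho)\in H^{2i-1}(\Gamma,A_p).$$

The following is an analogue of the rigidity of Cheeger-Simons classes. The pairing in the proof is the one used by Soul\'e \cite{So}.

\begin{lm}\label{lmrig}
Let $\Gamma$ be a finitely generated group, $R$ be a connected scheme of finite type over $\bar\F_p$ and $\rho\colon\Gamma\to GL_r(\cO(R))$ be a homomorphism. If $i\ge2$, the class $cs_i(\rho_x)$ is independent of $x\in R(\bar\F_p)$.
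\end{lm}

\begin{proof}
Any two points are joined by a chain of curves. Hence we may assume that $\rho$ is defined on a smooth geometrically connected affine curve $C$ over a finite field $k$, and compare two points $x,y\in C(k)$. Since $A_p$ is divisible, it suffices to compare the values on an element $z\in H_{2i-1}(\Gamma,\Z)$.

For $\Lambda=\Z/\ell^n\Z(i)$, the equivariant Chern class of $\rho$ lies in
$$H^{2i}(C,\Gamma;\Lambda)=\Hom_{D(\Z)}(C_*(\Gamma,\Z),R\Gamma(C,\Lambda)[2i]).$$
Evaluating it on $z$ and passing to the limit, we obtain $s\in H^1(C,\Z_\ell(i))$. The group $H^1(C_{\bar k},\Z_\ell(i))$ is torsion free, and its weights are at most $2-2i<0$. Thus it has no non-zero Frobenius invariant, and $s$ comes from $H^1(k,\Z_\ell(i))$. In particular, we have $x^*s=y^*s$.

The evaluation on $z$ commutes with boundary maps. Hence $x^*s$ is, up to a sign depending only on $i$, the image of $\langle cs_i(\rho_x),z\rangle$ by the isomorphism $H^0(k,\Q_\ell/\Z_\ell(i))\to H^1(k,\Z_\ell(i))$. The same holds for $y$, and the two values are equal.
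\end{proof}

\section{Theorem}\label{sthm}

Let $K$ be a field finitely generated over $\Q$ and $U$ be a smooth variety over $K$. The Hochschild-Serre spectral sequence defines a filtration $F^\bullet$ on $H^{2i}(U,\Q_\ell(i))$. The subspace $F^1$ consists of the classes vanishing on $U_{\bar K}$, and $F^2$ is the kernel of the Abel-Jacobi map
$$F^1H^{2i}(U,\Q_\ell(i))\longrightarrow H^1(K,H^{2i-1}(U_{\bar K},\Q_\ell(i))).$$
To check that a class lies in $F^2$, we may replace $K$ by a finitely generated extension. Indeed, the map of absolute Galois groups has open image, so the restriction is injective on $H^1$ with coefficients in a $\Q_\ell$-vector space.

Let $X$ be a projective smooth geometrically connected variety over $K$, with a fixed ample divisor, and let $D$ be a divisor with simple normal crossings. By a logarithmic connection, we mean a vector bundle $E$ with an integrable connection $\nabla\colon E\to E\otimes\Omega^1_X(\log D)$. It is semi-stable if no non-zero $\nabla$-stable subsheaf of $E_{\bar K}$ has larger slope than $E$.

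\begin{thm}\label{thmain}
Let $E$ be a semi-stable logarithmic connection on $(X,D)$ such that $c_j(E)=0$ in $H^{2j}(X_{\bar K},\Q_\ell(j))$ for every $j\ge1$. Then, for every $i\ge2$, we have
$$c_i(E)\in F^2H^{2i}(X,\Q_\ell(i)).$$
\end{thm}

The case $i=1$ has to be excluded, because every line bundle algebraically equivalent to $0$ carries an integrable connection. The assumptions can be verified on the residues.

\begin{lm}\label{lmres}
Embed $K$ in $\C$ and let $\lambda\colon\C\to\Q$ be a $\Q$-linear map with $\lambda(1)=1$. If $\lambda$ kills all the eigenvalues of the residues of a logarithmic connection $E$, then $E$ satisfies the assumptions of Theorem {\rm\ref{thmain}}.
\end{lm}

\begin{proof}
We work over $\C$. Let $\iota_a\colon D_a\to X$ be the components of $D$ and $R_a$ be the residues. Let $E|_{D_a}=\bigoplus_\alpha E_{a,\alpha}$ be the decomposition into the generalized eigenspaces of $R_a$. By \cite[Appendix B]{EV1}, the Atiyah class ${\rm at}(E)$ is, up to sign, the image of $(R_a)$ by the boundary map of the residue sequence. Hence $\Tr({\rm at}(E)^j)$ is, up to sign, the sum of the Gysin images of $\Tr(R_a\cdot{\rm at}(E|_{D_a})^{j-1})$.

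The nilpotent part of $R_a$ contributes $0$. To see this, pull back to a smooth modification of $D_a$ on which its kernel filtration extends to a filtration by subbundles, and use the additivity of the trace. We obtain
$$j\cdot ch_j(E)=\pm\sum_{a,\alpha}\alpha\cdot\iota_{a*}ch_{j-1}(E_{a,\alpha})$$
in $H^j(X,\Omega^j_X)$. Since all the classes are of type $(j,j)$, this equality holds in $H^{2j}(X,\Q(j))\otimes\C$. Applying $1\otimes\lambda$, we get $ch_j(E)=0$ for $j\ge1$.

If $E'\subset E$ is saturated and $\nabla$-stable, then $\det E'$ is a logarithmic connection whose residues are killed by $\lambda$. By the above, $E'$ has degree $0$. Thus $E$ is semi-stable.
\end{proof}

\begin{cor}\label{cormain}
Let $K$ be a field finitely generated over $\Q$.

{\rm 1.} If $E$ is a logarithmic connection on $(X,D)$ with nilpotent residues, then $c_i(E)\in F^2H^{2i}(X,\Q_\ell(i))$ for $i\ge2$.

{\rm 2.} Let $U$ be a smooth quasi-projective variety over $K$ and $E$ be a vector bundle on $U$ with a regular integrable connection. Then $c_i(E)\in F^2H^{2i}(U,\Q_\ell(i))$ for $i\ge2$.

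{\rm 3.} Let $U$ be as in {\rm 2} and $Z\to U$ be a proper smooth morphism. Then $c_i({\mathcal H}^q_{dR}(Z/U))\in F^2H^{2i}(U,\Q_\ell(i))$ for every $q$ and $i\ge1$.
\end{cor}

\begin{proof}
1. This follows from Lemma \ref{lmres} and Theorem \ref{thmain}.

2. We enlarge $K\subset\C$ whenever necessary and write $U=X\setminus D$. Choose $\lambda$ as in Lemma \ref{lmres} and an integer $m\ge1$ such that $m\lambda(\alpha)\in\Z$ for every exponent $\alpha$ of $E$ along $D$. By \cite[Theorem 17]{Kaw}, there is a finite flat covering $g\colon X'\to X$ with $X'$ smooth and $g^*D=mD'$, where $D'$ has simple normal crossings. The exponents of $g^*E$ along $D'$ lie in $\Z+{\rm Ker}\,\lambda$.

Choose a set of representatives of $\C/\Z$ containing ${\rm Ker}\,\lambda$. By \cite[II, 5.4]{D1}, the connection $g^*E$ extends to a logarithmic connection on $(X',D')$ whose residues have their eigenvalues in this set, and hence in ${\rm Ker}\,\lambda$. We apply Lemma \ref{lmres} and Theorem \ref{thmain} to this extension, restrict to $g^{-1}(U)$ and push forward to $U$. It follows that $\deg g\cdot c_i(E)\in F^2$.

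3. The Gauss-Manin connection is regular \cite[II, 7.9]{D1}, so the case $i\ge2$ follows from 2. Its monodromy preserves a lattice. Hence the square of its determinant is geometrically trivial, and $c_1$ is torsion in ${\rm Pic}(U)$.
\end{proof}

\begin{ex}
{\rm Let $(X,D)$ be the toroidal compactification of the quotient of the $d$-dimensional ball by a neat lattice in $SU(d,1)$, arithmetic or not. The canonical extension of the standard local system has trivial determinant. Up to duality and a twist by a line bundle, its graded Hodge bundle is $\cO_X\oplus\Omega^1_X(\log D)$. Over a finitely generated field of definition, Corollary \ref{cormain}.1 gives
$$c(\Omega^1_X(\log D))\equiv\Bigl(1+\frac{c_1(\Omega^1_X(\log D))}{d+1}\Bigr)^{d+1}\pmod{F^2}.$$
This refines the proportionality theorem of Hirzebruch and Mumford \cite{M}.}
\end{ex}

\section{Transcendental argument}\label{strs}

Let $(X,D)$ be as above, for the moment over any field $L$ of characteristic $0$, and put $U=X\setminus D$. Let $p\ne\ell$ be a prime, $q$ be a power of $p$ and $G=GL_r(\F_q)$. We say that a $G$-torsor $P$ over $U$ is {\em of exponent $p$} if its geometric inertia groups along the components of $D$ are killed by $p$.

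Let $X(p)\to X$ be the stack of $p$-th roots of the components of $D$. By Abhyankar's lemma, a torsor of exponent $p$ extends to $X(p)$ and defines a morphism $X(p)\to BG_L$. The stabilizers of $X(p)$ are $p$-groups. Hence $X(p)$ and $X$ have the same cohomology with coefficients in $\Lambda=\Z/\ell^n\Z(i)$, $\Z_\ell(i)$ or $\Q_\ell/\Z_\ell(i)$, and we obtain
\begin{equation}
P^*\colon H^*(BG_L,\Lambda)\longrightarrow H^*(X,\Lambda).
\label{eqP}
\end{equation}
Let $\bar P$ be the normalization of $X$ in $P$. The stack $[\bar P/G]$ also has the same cohomology as $X$, for the same reason. The morphism $X(p)\to BG_L$ factors through it, so (\ref{eqP}) may be computed on $[\bar P/G]$ as well.

If $L$ is algebraically closed, we pull back the secondary class of the standard representation of $G$ in the same way. This defines
$$cs_i(P)\in H^{2i-1}(X,A_p),$$
where $A_p$ is a constant sheaf.

\begin{pr}\label{prbd}
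Let $(X,D)$ be defined over a field $K$ finitely generated over $\Q$, and let $r\ge1$ and $i\ge2$. There is an integer $N\ge1$ with the following property. For every prime $p\ge r$ different from $\ell$, every power $q$ of $p$ and every $GL_r(\F_q)$-torsor $P$ of exponent $p$ over $U_{\bar K}$, we have $N\cdot cs_i(P)=0$.
\end{pr}

\begin{proof}
For each $p$, let $\Sigma_p\subset H^{2i-1}(X_{\bar K},A_p)$ be the set of the classes $cs_i(P)$, for all $q$ and $P$. We first bound its cardinality.

Embed $\bar K$ in $\C$. The group $\Gamma=\pi_1(U(\C))$ is finitely generated. Let $\gamma_a\in\Gamma$ be loops around the components of $D$. The quotient $\Gamma_p$ of $\Gamma$ by the relations $\gamma_a^p=1$ is the fundamental group of the orbifold $X(p)(\C)$. If $P$ corresponds to a representation $\rho$, then $cs_i(P)$ is the image of $cs_i(\rho)$ by the map
$$H^{2i-1}(\Gamma_p,A_p)\to H^{2i-1}(X(p)(\C),A_p)=H^{2i-1}(X_{\bar K},A_p).$$

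Let $R$ be the closed subscheme of the $\Z$-scheme $\Hom(\Gamma,GL_r)$ defined by the equations $(\rho(\gamma_a)-1)^r=0$. It is of finite type over $\Z$. Hence there is an integer $n$ such that every geometric fiber of $R$ has at most $n$ connected components. Every torsor of exponent $p$ comes from a point of $R(\bar\F_p)$. Since $p\ge r$, the universal representation on $R_{\bar\F_p}$ factors through $\Gamma_p$. By Lemma \ref{lmrig}, the set $\Sigma_p$ has at most $n$ elements.

The group $\Gal(\bar K/K)$ permutes the torsors of exponent $p$, and we have $\sigma^*cs_i(P)=cs_i(\sigma^*P)$. Here it acts trivially on the coefficient group $A_p$. Thus $\Sigma_p$ is stable, and $\sigma^{n!}$ fixes it pointwise for every $\sigma$.

Take for $\sigma$ a Frobenius element at a closed point of a model of $K$ over $\Z[1/\ell]$ where $X$ has good reduction. By \cite{D2}, no eigenvalue of $\sigma$ on $H^{2i-1}(X_{\bar K},\Q_\ell)$ is a root of unity. Hence the kernel of $\sigma^{n!}-1$ on $H^{2i-1}(X_{\bar K},\Q_\ell/\Z_\ell)$ is finite. Since $A_p\simeq\Q_\ell/\Z_\ell$, its order $N$ has the required property.
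\end{proof}

\section{Specialization}\label{ssp}

Let $L$ be a finite extension of $\Q_p$, where $p\ne\ell$. Let $\cO$ be its integer ring, ${\mathfrak m}$ the maximal ideal and $k$ the residue field. Let $Y$ be a projective $\cO$-scheme with an action of a finite group $G$, and put $\cZ=[Y/G]$. The proper base change theorem gives a map
$$sp\colon H^*(\cZ_k,\Z_\ell(i))\simeq H^*(\cZ,\Z_\ell(i))\longrightarrow H^*(\cZ_L,\Z_\ell(i)).$$
Thus a vector bundle on $\cZ\otimes\cO/p$ has Chern classes on the generic fiber, even if it does not lift. We show that they are invariant under small isogenies.

\begin{lm}\label{lmiso}
Let $u\colon M\to M'$ be a morphism of vector bundles of the same rank on $\cZ\otimes\cO/p$. Let $b\in\cO$ be an element such that $p\in b{\mathfrak m}$, and assume that $b$ is locally a multiple of $\det u$. Then $sp\,c_i(M)=sp\,c_i(M')$ for every $i$.
\end{lm}

\begin{proof}
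The cohomology groups with finite coefficients are finite, so it suffices to treat $\Lambda=\Z/\ell^n\Z(i)$. Let $\iota$ and $j$ be the immersions of the closed and the generic fiber, and put $\Psi=\iota^*Rj_*\Lambda$. By proper base change, we have $H^*(\cZ_L,\Lambda)=H^*(\cZ_k,\Psi)$, and $sp$ is induced by $\Lambda\to\Psi$.

Let $V$ be a large multiple of the regular representation of $G$ over $\cO$, regarded as an affine space. Let $V^\circ$ be the open subscheme where $G$ acts freely. We may assume that its complement has codimension greater than $i+1$ in both fibers. The quotient $(Y\times V^\circ)/G$ is a quasi-projective scheme, and it is open in a vector bundle over $\cZ$. By Jouanolou's lemma, it carries a torsor $Z$ under a vector bundle such that $Z$ is affine. The morphism $Z\to\cZ$ is smooth, so the formation of $\Psi$ commutes with it. By homotopy invariance and semi-purity, the map $H^{2i}(\cZ_k,\Psi)\to H^{2i}(Z_k,\Psi)$ is injective.

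Let $Z^h$ be the henselization of $Z$ along $Z_k$. The bundles lift to bundles $\widetilde M$ and $\widetilde M'$ on $Z^h$. Since $Z^h$ is affine, the map $u$ lifts to $\tilde u$. In the local ring at a closed point of $Z^h$, we have $b\in(\det\tilde u,p)$. Since $p/b$ lies in the maximal ideal, this implies $b\in(\det\tilde u)$. Hence $\tilde u$ is an isomorphism on $Z^h_L$.

The images of $c_i(M)$ and $c_i(M')$ in $H^{2i}(Z_k,\Psi)$ are the images of $c_i(\widetilde M)$ and $c_i(\widetilde M')$ by the composition
$$H^{2i}(Z^h,\Lambda)\to H^{2i}(Z^h_L,\Lambda)\to H^{2i}(Z_k,\Psi).$$
They already agree in the middle group.
\end{proof}

\section{Crystalline representations}\label{scris}

In this section, $k$ is a finite field of characteristic $p\ne2,\ell$ and $W=W(k)$. Let $X$ be a projective smooth $W$-scheme with geometrically connected fibers. Let $D$ be a relative divisor with simple normal crossings and put $U=X\setminus D$. Let $F$ be the absolute Frobenius of $X_k$. We fix an integer $r\ge1$, put $w=r-1$ and assume
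$$p>r^2.$$
This implies $w\le rw\le p-2$.

A {\em chart} is an affine open $\Spec R\subset X$ meeting $X_k$, with \'etale coordinates $t_1,\dots,t_d$ such that $D={\rm div}(t_1\cdots t_d)$ and each $t_j$ is a unit or an equation of a component of $D$. Charts cover $X_k$. On the $p$-adic completion $\hat R$, there is a unique lifting $\Phi$ of the Frobenius with $\Phi(t_j)=t_j^p$. If $\Phi'$ is the lifting defined by other such coordinates $t'$, we write
\begin{equation}
\Phi'(t_j)=t_j^p(1+ph_j),\qquad h_j\in\hat R.
\label{eqh}
\end{equation}

A {\em filtered connection} is a logarithmic connection $E$ of rank $r$ on $(X_k,D_k)$ with a filtration $E=\Fil^0\supset\dots\supset\Fil^{w+1}=0$ by subbundles such that $\nabla\Fil^a\subset\Fil^{a-1}\otimes\Omega^1(\log D)$. On a chart, put $\nabla_j=\nabla(t_j\partial/\partial t_j)$. These operators induce commuting linear maps $\theta_j$ of degree $-1$ on $\Gr E$.

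We recall the inverse Cartier transform $C^{-1}\Gr E$ of Ogus-Vologodsky \cite{OV} and Schepler \cite{Sch}, in the form given in \cite{LSZ1}. On a chart, it is the bundle $F^*\Gr E$ with the connection
\begin{equation}
\nabla_j(F^*e)=F^*(\theta_je).
\label{eqC}
\end{equation}
The copy defined by $t'$ is identified with the copy defined by $t$ by the map $\exp(\sum_jh_jF^*\theta_j)$. In particular, $C^{-1}\Gr E$ has a filtration with graded pieces $F^*\Gr^aE$. By the splitting principle, we have
\begin{equation}
c_i(C^{-1}\Gr E)=p^ic_i(E)\quad\text{in }H^{2i}(X_k,\Z_\ell(i)).
\label{eqpi}
\end{equation}

We use the following known result.

\begin{thm}[Lan-Sheng-Zuo, Langer]\label{thflow}
Let $E$ be a semi-stable logarithmic connection of rank $r$ on $(X_k,D_k)$ whose Chern classes of positive degree vanish in the $\Q_\ell$-cohomology of $X_{\bar k}$. After a finite extension of $k$, there exist integers $m\ge0$, $f\ge1$ and filtered connections $E_0,\dots,E_{m+f}$ such that, as connections, $E_0=E$, $E_{n+1}=C^{-1}\Gr E_n$ and $E_{m+f}\simeq E_m$.
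\end{thm}

The filtrations, with semi-stable graded Higgs sheaves, are constructed in \cite[\S5]{La1} and \cite[Appendix]{LSZ2}. The periodicity follows from boundedness over a finite field. For the logarithmic case, including the local freeness of the graded sheaves, see \cite[\S\S1--2]{La2}; cf.\ also \cite{A}.

A {\em periodic flow} is a family $(E_n)_{n\in\Z/f\Z}$ of filtered connections with isomorphisms of connections $C^{-1}\Gr E_n\to E_{n+1}$. We put $q=p^f$ and $G=GL_r(\F_q)$ and assume $\F_q\subset k$. Let $V=k^r$ be the standard representation of $G$. Let $L$ be the field obtained by adjoining to $W[1/p]$ the $p$-th roots of unity and an element $\pi$ with
$$\pi^p=-p.$$
Its integer ring $\cO$ has residue field $k$.

\begin{thm}\label{thcomp}
For a periodic flow $(E_n)$, there is a $G$-torsor $P$ of exponent $p$ over $U_L$ such that
$$sp\,c_i(E_0)=P^*(sp\,c_i(V))$$
in $H^{2i}(X_L,\Z_\ell(i))$ for every $i$.
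\end{thm}

The torsor is obtained by the method of Fontaine-Laffaille \cite{FL} and Faltings \cite{F}. We go through the construction, since we need an integral period map on a finite covering of all of $X$, including the boundary.

Let $\Spec R$ be a chart. A {\em test algebra} $B$ is the normalization of $\hat R\otimes_W\cO$ in a finite \'etale algebra over its fraction field. A {\em frame} of $B$ consists of coordinates $t$ as above and a ring homomorphism $\iota\colon\hat R\to B$ such that $\iota\circ\Phi$ is the structure map. For given $t$, a frame amounts to a choice of $p$-th roots $\iota(t_j)$ of the $t_j$.

We have $\iota(a)^p\equiv a\bmod p$. Since $B$ is normal, $x^p\in pB$ implies $x\in\pi B$. Hence the maps $\iota$ of all frames agree modulo $\pi$. For two frames $(t,\iota)$ and $(t',\iota')$, put $u_j=\iota'(t_j)/\iota(t_j)$. Applying $\iota'$ to (\ref{eqh}), we get
$$u_j^p=(1+p\iota'(h_j))^{-1}.$$
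By normality, we have $u_j=1+\pi y_j$ with $y_j\in B$. We expand $(1+\pi y_j)^p$, using $\pi^p=-p$ and $\frac1p\binom pn\equiv(-1)^{n-1}/n\bmod p$ for $0<n<p$. This gives
\begin{equation}
y_j^p=\log u_j+\iota'(h_j)\quad\text{in }B/p.
\label{eqkey}
\end{equation}
Here the logarithm is truncated in degrees less than $p$; note that $\pi^p=0$ in $B/p$.

Let $E$ be a filtered connection. Given a frame, we put $M(E)=\iota^*E=E\otimes_{\hat R,\iota}B/p$. The modules defined by two frames are identified by the Taylor formula
\begin{equation}
\iota'^*e\longmapsto\sum_{|I|<p}\frac{(\log u)^I}{I!}\,\iota^*(\nabla^Ie).
\label{eqT}
\end{equation}
This is the pull-back of the stratification defined by $\nabla$ on the $(p-1)$-st infinitesimal neighborhood of the logarithmic diagonal \cite[\S6]{Kat}. Hence these identifications are transitive, and $M(E)$ does not depend on the frame.

\begin{lm}\label{lmphi}
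The submodule $M'(E)=\sum_a\pi^{w-a}\iota^*\Fil^aE$ of $M(E)$ and the additive map
$$\varphi\colon M'(E)\to M(C^{-1}\Gr E),\qquad
\pi^{w-a}x\cdot\iota^*e\longmapsto x^p\cdot\iota^*F^*\bar e,$$
are independent of the frame. Here $x\in B$, $e\in\Fil^aE$ and $\bar e$ is the class of $e$ in $\Gr^aE$. The module $M(C^{-1}\Gr E)$ has a filtration, independent of the frame, with graded pieces $\Gr^aE\otimes_RB/p$.
\end{lm}

\begin{proof}
By the transversality of the filtration, the map (\ref{eqT}) preserves $M'(E)$. Since $w+1\le p$, the rule $\pi^{w-a}\iota^*e\mapsto\iota^*\bar e$ defines an isomorphism
$$M'(E)/\pi M'(E)\longrightarrow\Gr E\otimes_{\hat R,\iota}B/\pi.$$
The map $\varphi$ is obtained from it by applying the $p$-th power map $B/\pi\to B/p$, and so is well defined for each frame. Since $\log u_j\equiv\pi y_j\bmod\pi^2$, a change of frame acts on the target of this isomorphism by $\exp(\sum_jy_j\theta_j)$.

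In every frame, $\iota\circ F$ is the structure map modulo $p$, so $M(C^{-1}\Gr E)$ is identified with $\Gr E\otimes_RB/p$. A change of frame is the gluing map $\exp(\sum_j\iota'(h_j)\theta_j)$ followed by (\ref{eqT}). By (\ref{eqC}), the latter equals $\exp(\sum_j\log u_j\cdot\theta_j)$. By (\ref{eqkey}), the composition is $\exp(\sum_jy_j^p\theta_j)$. This shows that $\varphi$ is compatible with the change of frame. It also shows the last assertion, since the $\theta_j$ lower the degree.
\end{proof}

For a periodic flow and a test algebra $B$ admitting a frame, we define
$$\cL(B)=\Bigl\{(x_n)\in\prod_{n\in\Z/f\Z}M'(E_n)\Bigm| x_{n+1}=\varphi(x_n)\Bigr\}.$$
It is an $\F_q$-vector space by $(a\cdot x)_n=a^{p^{n-1}}x_n$. By Lemma \ref{lmphi}, it is functorial in $B$ and compatible with shrinking the chart.

Assume that the chart is so small that all the $\Gr^aE_n$ are free. Let $B_0=(\hat R\otimes_W\cO)[t_1^{1/p},\dots,t_d^{1/p}]$, with its tautological frame. In bases adapted to the filtrations, we write $x_n=\Delta_nz_n$. Here $\Delta_n$ is a diagonal matrix with entries of the form $\pi^{w-a}$. For a test algebra $B$ over $B_0$, the equations defining $\cL(B)$ are the reductions modulo $p$ of
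\begin{equation}
\Delta_{n+1}z_{n+1}=\Theta_nz_n^{(p)}\qquad(n\in\Z/f\Z)
\label{eqz}
\end{equation}
for some $\Theta_n\in GL_r(B_0)$, where $z^{(p)}$ is obtained by raising each entry to the $p$-th power. An element $(x_n)\in\cL(B)$ determines $(z_n)$ modulo $\pi$. Conversely it is determined by $(z_n)$ modulo $\pi$, by (\ref{eqz}).

\begin{lm}\label{lmH}
Let $B$ be a ring, complete with respect to a non-zero divisor $\pi$ such that $p\in\pi^pB$. Let $\Theta_n\in GL_r(B)$ and let $\Delta_n$ be as above. Then every solution of {\rm(\ref{eqz})} modulo $\pi^p$ is congruent modulo $\pi$ to a unique solution in $B$.
\end{lm}

\begin{proof}
Lift the given solution to vectors $z_n$ and substitute $z_n+\pi\delta_n$ in (\ref{eqz}). The polynomial $(z+\pi\delta)^p-z^p$ in $\delta$ has coefficients divisible by $\pi^p$. Thus the equations become $\pi\Delta_{n+1}\delta_{n+1}=\pi^pQ_n(\delta_n)$ for polynomial maps $Q_n$ over $B$. Since $w\le p-2$, they have the form $\delta=\pi Q(\delta)$. This has a unique solution, by successive approximation.
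\end{proof}

\begin{lm}\label{lmY}
There exist a $p$-group $G_0$ and a normal scheme $Y$, finite over $X_\cO$, with an action of $G\times G_0$, having the following properties.

{\rm 1.} The quotient of $Y_L$ by $G\times G_0$ is $X_L$, and the stabilizers of the geometric points of $Y_L$ are $p$-groups. The quotient $Y_L/G_0$ is the normalization $\bar P$ of $X_L$ in a $G$-torsor $P$ of exponent $p$ over $U_L$.

{\rm 2.} Over a sufficiently small chart, the $p$-adic completion of $Y$ is given by a test algebra $B$ admitting a frame. There are linear maps $\F_q^r\to\cL(B)$, compatible with restriction and equivariant for $G\times G_0$, which give a basis of the space of solutions at each geometric point of $\Spec B[1/p]$.
\end{lm}

\begin{proof}
The equations (\ref{eqz}) express the $p$-th powers of the $rf$ unknowns as linear forms in them. Hence they define a free $B_0$-algebra of rank $p^{rf}=q^r$. Up to the order of the rows, their Jacobian matrix is the product of ${\rm diag}(\Delta_n)$ and a matrix congruent to $1$ modulo $\pi$. Thus this algebra is \'etale after inverting $p$. By Lemma \ref{lmH}, it represents $\cL$ on the test algebras over $B_0$. Apply this to the normalizations of $B_0$ in finite \'etale $B_0[1/p]$-algebras. We find that $\cL$ defines a local system of $\F_q$-vector spaces of rank $r$ on $\Spec B_0[1/p]$. By functoriality, it is equivariant for the action of $\mu_p^d$ on $B_0$.

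Cover $X_k$ by finitely many such charts. Let $Y_0$ be the normalization of $X_\cO$ in the field generated by the $p$-th roots of all their coordinates. Its Galois group $G_0$ is a $p$-group. Over each chart, pull back the local system to the generic fiber of the completion of $Y_0$. Then take the normalization of this completion in the $G$-torsor of bases. Since $\cL$ is independent of the frame, these finite algebras glue, together with the action of $G\times G_0$. Here we use that normalization commutes with completed localization, the rings being excellent. By Grothendieck's existence theorem, we obtain a finite $Y_0$-scheme $Y$. It satisfies 2 by construction.

Since $Y_0$ is proper, every closed point of $Y_{0,L}$ lies in the generic fiber of the completion over one of the charts. Hence $Y$ is normal and $Y_L\to Y_{0,L}$ is a $G$-torsor. It follows that the quotient is $X_L$ and that the stabilizers inject into $G_0$. Over a completed chart, $Y_L/G_0$ is the quotient by $\mu_p^d$ of the torsor of bases over $B_0[1/p]$. The covering $\Spec B_0[1/p]$ is \'etale outside $D$ and has ramification index $p$ along $D$. This proves the last assertion in 1.
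\end{proof}

The modules $M(E_1)$ glue to a $G\times G_0$-equivariant vector bundle $M$ on $Y\otimes\cO/p$. The components $x_1$ of the solutions in Lemma \ref{lmY}.2 define an equivariant period map
$$u\colon V\otimes_k\cO_Y/p\longrightarrow M.$$

\begin{lm}\label{lmdet}
The element $\pi^{p-1}$ is locally a multiple of $\det u$.
\end{lm}

\begin{proof}
Let $B$ be as in Lemma \ref{lmY}.2 and let $\delta\in B$ be a lifting of $\det u$. Let $B\to\cO_C$ be an $\cO$-homomorphism to the valuation ring of a complete algebraically closed extension $C$ of $L$, with real valuation $v$ normalized by $v(p)=1$. We show
\begin{equation}
v(\delta)\le\frac{rw}{p-1}.
\label{eqv}
\end{equation}

The ring $\cO_C^\flat=\varprojlim_{x\mapsto x^p}\cO_C/p$ is a complete valuation ring of characteristic $p$. If $\pi^\flat$ is a lifting of $\pi\in\cO_C/p$, we have $\cO_C/p=\cO_C^\flat/(\pi^\flat)^p$. We normalize the valuation by $v(\pi^\flat)=1/p$. Replace $\pi$ by $\pi^\flat$ in $\Delta_n$, and lift the matrices $\Theta_n\bmod p$ to $\cO_C^\flat$. By Lemma \ref{lmH}, the space of solutions $(x_n)$ modulo $p$ is in bijection with the space of solutions of (\ref{eqz}) in $\cO_C^\flat$. In characteristic $p$ the equations are additive, and this bijection is $\F_q$-linear. So our basis lifts to an $\F_q$-basis.

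Let $Z_n$ be the matrix whose columns are the components $z_n$ of the lifted basis. Over the fraction field, the columns of $Z_n$ are fixed by a bijective $q$-linear map and are linearly independent over $\F_q$. Hence they are linearly independent over the field, by the usual argument with a shortest linear relation. Thus $v_n=v(\det Z_n)$ is finite. By (\ref{eqz}), we have
$$pv_n=v_{n+1}+v(\det\Delta_{n+1})\le v_{n+1}+rw/p.$$
Taking $n$ with $v_n$ maximal, we see that every $v_n$ is at most $rw/(p(p-1))$. The matrix of $u$ is the reduction of $\Theta_0Z_0^{(p)}$, whose determinant has valuation $pv_0\le rw/(p-1)<1$. This proves (\ref{eqv}).

Applying (\ref{eqv}) to the maximal ideals of $B[1/p]$, we see that $\delta$ is invertible in $B[1/p]$. We also apply it to the primes of height one containing $p$. Since $rw\le p-2$, we have $rw/(p-1)\le(p-1)/p$. As $B$ is normal, we conclude that $\pi^{p-1}/\delta\in B$.
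\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thcomp}}]
Put $\cZ=[Y/(G\times G_0)]$. By Lemma \ref{lmphi}, the bundle $M=M(C^{-1}\Gr E_0)$ has the same Chern classes on $\cZ_k$ as the pull-back of $E_0$. The source of $u$ is the pull-back of $V$ by $\cZ\to BG$. By Lemma \ref{lmdet}, we may apply Lemma \ref{lmiso} with $b=\pi^{p-1}$. Thus $sp\,c_i(E_0)$ and $sp\,c_i(V)$ have the same pull-back to $\cZ_L$.

By Lemma \ref{lmY}.1, the morphisms $\cZ_L\to[\bar P/G]\to X_L$ induce isomorphisms on cohomology with coefficients in $\Z_\ell(i)$. Since $P^*$ can be computed on $[\bar P/G]$, we obtain the required equality.
\end{proof}

\section{Arithmetic argument}\label{sart}

A class in $H^1$ is the same as an affine action, and it vanishes if and only if the action has a fixed point. We use the following criterion. The appearance of homotheties in the Zariski closure of a Frobenius element is an observation of Deligne, see \cite{Se2}.

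\begin{lm}\label{lmfix}
Let $\Pi$ be a compact group of affine transformations of a finite dimensional $\Q_\ell$-vector space. We assume the following conditions.

{\rm(1)} Every element of $\Pi$ has a fixed point.

{\rm(2)} For each $g$ in a dense subset of $\Pi$, the eigenvalues of the linear part of $g$ are algebraic numbers, all of whose complex conjugates have one and the same absolute value, different from $1$.

\noindent Then $\Pi$ has a fixed point.
\end{lm}

\begin{proof}
Let ${\mathcal G}$ be the Zariski closure of $\Pi$ in the affine group. An element $g$ as in (2) has a unique fixed point $x_g$. Every multiplicative relation $\prod\alpha_j^{n_j}=1$ among its eigenvalues satisfies $\sum n_j=0$. Hence the Zariski closure of the group generated by the semi-simple part of $g$ contains the homotheties with center $x_g$. In particular, $\Lie{\mathcal G}$ contains the vector field $x\mapsto x-x_g$.

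Suppose $x_g\ne x_h$ for two such elements. The bracket of the two vector fields is a non-zero constant vector field. Since $\Lie{\mathcal G}$ is the algebraic hull of the Lie algebra of the $\ell$-adic Lie group $\Pi$, we have $[\Lie{\mathcal G},\Lie{\mathcal G}]\subset\Lie\Pi$ by \cite[Corollary 7.9]{Bo}. Thus $\Pi$ contains a non-trivial translation, contrary to (1). Therefore all the $x_g$ coincide, and this point is fixed by $\Pi$ by density.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thmain}}]
Let $r$ be the rank of $E$, fix $i\ge2$ and let $N$ be as in Proposition \ref{prbd}. Choose a connected smooth scheme $S$ of finite type over $\Z[1/2\ell]$, with function field $K$, over which $X$, $D$, the polarization and $E$ extend. Shrinking $S$, we may assume that every residue characteristic at a closed point exceeds $r^2$. Since semi-stability is an open condition, we may also assume that $E$ is semi-stable on every fiber. By smooth and proper base change, its Chern classes vanish in the $\Q_\ell$-cohomology of every geometric fiber.

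Let $T$ be the quotient of $H^{2i-1}(X_{\bar K},\Z_\ell(i))$ by its torsion part. Choose an integer $e\ge1$ such that $e\cdot c_i(E)$ vanishes in $H^{2i}(X_{\bar K},\Z_\ell(i))$. The Leray spectral sequence attaches to $e\cdot c_i(E)$ a class
$$\xi\in H^1(\pi_1(S),T).$$
It suffices to show that $\xi$ vanishes in $H^1(\pi_1(S),T\otimes\Q)$. A cocycle representing $\xi$ defines an affine action of $\pi_1(S)$ on $T\otimes\Q$ which preserves the compact subset $N^{-1}T$. We will show that every Frobenius element has a fixed point in $N^{-1}T$.

Let $s$ be a closed point of $S$, of residue characteristic $p$. Since $S$ is smooth, $s$ lifts to a point with values in $W(\kappa(s))$. By choosing algebraically independent values for \'etale coordinates, we may assume that the generic point of the lifting maps to the generic point of $S$. We pull back $X$, $D$ and $E$ by this lifting and apply Theorem \ref{thflow} to the closed fiber. Over a finite extension $k$ of $\kappa(s)$ containing $\F_{p^f}$, we obtain a periodic flow $E_m,\dots,E_{m+f-1}$. By (\ref{eqpi}) and Theorem \ref{thcomp}, there are a $p$-adic field $L\supset K$ and a torsor $P$ of exponent $p$ over $U_L$ such that
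$$p^{mi}c_i(E)=P^*(sp\,c_i(V))\quad\text{in }H^{2i}(X_L,\Z_\ell(i)).$$

By (\ref{eqchat}), the right hand side is the image of
$$\hat c=P^*(sp\,\hat c_i(V))\in H^{2i-1}(X_L,\Q_\ell/\Z_\ell(i))$$
by the boundary map $\partial$. Identify the roots of unity of $\ell$-power order in $\bar L$ and in $\bar\F_p$. Then the restriction of $\hat c$ to $X_{\bar L}$ is $cs_i(P)$. Torsors and cohomology do not change under the extension $\bar L/\bar K$. Hence, by Proposition \ref{prbd}, the class $N\hat c$ lies in the first step $F^1$ of the Hochschild-Serre filtration.

The map $\partial$ respects this filtration. On the first graded piece, it is induced by
$$H^{2i-2}(X_{\bar L},\Q_\ell/\Z_\ell(i))\longrightarrow H^{2i-1}(X_{\bar L},\Z_\ell(i)),$$
whose image is torsion. Hence $\partial(N\hat c)$ has class $0$ in $H^1(L,T)$. Since $p$ is invertible in $\Z_\ell$, it follows that $N\xi$ restricts to $0$ in $H^1(L,T)$. In other words, $\Gal(\bar L/L)$ fixes a point of $N^{-1}T$.

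The image of $\Gal(\bar L/L)$ in $\pi_1(S)$ contains a positive power of a Frobenius element $g$ at $s$. By \cite{D2}, the representation $T\otimes\Q$ is pure of weight $-1$. Hence $g$ and its positive powers have the same unique fixed point, and this point lies in $N^{-1}T$. Since $N^{-1}T$ is stable, the same holds for every conjugate of $g$.

As $N^{-1}T$ is compact, the elements of $\pi_1(S)$ having a fixed point in it form a closed subset. The Frobenius elements are dense, by the Chebotarev density theorem \cite[Theorem 7]{Se1}. Thus the image of $\pi_1(S)$ satisfies both conditions of Lemma \ref{lmfix}. It has a fixed point, and $\xi$ vanishes in $H^1(\pi_1(S),T\otimes\Q)$.
\end{proof}

\end{document}
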